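\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newtheorem*{problem}{Problem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{step}{Step}
\allowdisplaybreaks

\begin{document}
\title{\bf A nonexistence theorem for the constant $Q$-curvature equation on three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\noindent\small{\bf Abstract:}
We show that the constant $Q$-curvature problem is not always solvable in dimension three: Every closed three-manifold $M$ carries a nonempty $C^2$-open set of metrics $g$ for which
$$P_gu=c\,u^{-7}\qquad\mathrm{on~~}M$$
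has no positive solution for any $c\in\R$, where $P_g$ is the Paneitz operator. The proof rests on a Liouville type theorem for a linearly perturbed Paneitz equation. We also find conformal classes in which the $Q$-curvature of every metric changes sign. In contrast, the problem has a unique solution up to scaling for a set of metrics that is open and dense in the $C^1$ topology.}

\medskip

{{\bf $\mathbf{2020}$ MSC:} 53C18, 35B53 (35J30, 58J37)}

\section{Introduction}

By the solution of the Yamabe problem \cite{Yamabe,Trudinger,Aubin,Schoen}, every conformal class on a closed manifold contains a metric of constant scalar curvature. The fourth order analogue concerns the operator of Paneitz \cite{Paneitz} and the $Q$-curvature of Branson \cite{Branson}. On a closed three-manifold $(M,g)$, always assumed connected, they are
\[
P_gu=\Delta_g^2u+\mathrm{div}_g\Big(4\Ric_g(\nabla u,\cdot)-\frac54R_g\,du\Big)-\frac12Q_gu,\qquad
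Q_g=-\frac14\Delta_gR_g-2|\Ric_g|^2+\frac{23}{32}R_g^2 .
\]
For smooth functions $u>0$ and $\varphi$ one has
\begin{equation}\label{cov}
P_{u^{-4}g}\varphi=u^7P_g(u\varphi),\qquad P_gu=-\frac12Q_{u^{-4}g}\,u^{-7}.
\end{equation}
Hence the conformal class $[g]$ contains a metric of constant $Q$-curvature if and only if
\begin{equation}\label{main}
P_gu=c\,u^{-7},\quad u>0\qquad\mathrm{on~~}M
\end{equation}
has a solution for some $c\in\R$. The two basic existence questions are the following.

\begin{problem}
Let $(M,g)$ be a closed three-manifold.
\begin{itemize}
\item[(a)] Does $[g]$ contain a metric of constant $Q$-curvature?
\item[(b)] Does $[g]$ at least contain a metric with $Q>0$, $Q\equiv0$ or $Q<0$?
\end{itemize}
\end{problem}

F. Hang and P. Yang state these questions for $n\geq5$ in \cite[Problems 3.3 and 3.1]{HYlect}, and they survey the three dimensional theory in Section 4 of the same paper. For existence theorems in higher dimensions, see \cite{CY,DM} when $n=4$ and \cite{GM,HY5,Li} when $n\geq5$.

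In dimension three, X. Xu and P. Yang \cite{XY} solved \eqref{main} when $P_g$ is positive. P. Yang and M. Zhu \cite{YZ} proved the associated sharp Sobolev inequality on the round sphere, where $P_g$ has a negative eigenvalue. Hang and Yang \cite{HY04} solved \eqref{main} by minimization under their condition $P^+$, which asks that the Paneitz energy be positive on nontrivial nonnegative functions with a zero. They later solved it when the Yamabe invariant is positive and $[g]$ contains a metric with $Q>0$; see \cite{HY3,HYsign}. To our knowledge, no three dimensional conformal class without a solution has been found before.

We show that both questions have a negative answer.

Our starting point is the linearly perturbed equation
\begin{equation}\label{pert}
P_gu+Vu=c\,u^{-7},\qquad V\geq0 .
\end{equation}
On the round sphere, with $V$ a small positive constant and $c=-1$, Hang and Yang \cite{HY20} conjectured that all positive solutions are constant. This was proved by S. Zhang \cite{Zhang}, and extended to higher order by A. Hyder and Q. A. Ng\^o \cite{HN}. We borrow the scheme of \cite[Section 2]{Zhang}. One tests the perturbed equation against the solution to control its $H^2$ norm by a weak norm, and then plays this bound against an integral identity. In \cite{Zhang} the identity is the Kazdan--Warner condition. Here it comes from a hyperbolic cusp.

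To state the results, fix a norm on $H^2(M)$. Integration by parts writes $\int_MvP_gu\,dV_g$ as
\begin{equation}\label{form}
\begin{aligned}
E_g(u,v)=\int_M\Big[&\Delta_gu\,\Delta_gv-4\Ric_g(\nabla u,\nabla v)+\frac54R_g\langle\nabla u,\nabla v\rangle\\
&+\frac18R_g\Delta_g(uv)+\Big(|\Ric_g|^2-\frac{23}{64}R_g^2\Big)uv\Big]dV_g .
\end{aligned}
\end{equation}
Put $E_{g,V}(u,v)=E_g(u,v)+\int_MVuv\,dV_g$. These are bounded bilinear forms on $H^2(M)$, and $\|\cdot\|$ denotes the operator norm of such a form. We first show that the perturbation in \eqref{pert} is geometric: $P_g+V$ is a limit of true Paneitz operators.

\begin{thm}\label{thm1}
Let $(M,g)$ be a closed three-manifold and let $V$ be a finite sum of squares of smooth functions. Then there are a constant $C$ and smooth symmetric $2$-tensors $h_\e$, defined for small $\e>0$, such that
\[
\|h_\e\|_{C^1}\leq C\e,\qquad \|E_{g+th_\e}-E_{g,t^2V}\|\leq C\e\qquad\forall~t\in[0,1].
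\]
\end{thm}

Next we prove a Liouville type theorem for \eqref{pert} which survives small changes of the operator.

\begin{thm}\label{thm2}
Let $M$ be a closed three-manifold and $\Lambda\geq1$. There exist a metric $g$, a sum $V$ of two squares of smooth functions and $\eta>0$ with the following property. Let $B$ be a bilinear form with $\|B-E_{g,V}\|<\eta$. Let $f\in C^0(M)$ satisfy either $f\leq0$, or $f>0$ and $\max f\leq\Lambda\min f$. Then no positive $u\in H^2(M)$ satisfies
\begin{equation}\label{weak}
B(u,\varphi)=\int_Mfu^{-7}\varphi\,dV_g\qquad\forall~\varphi\in H^2(M).
\end{equation}
In particular, \eqref{pert} has no positive solution for any $c\in\R$.
\end{thm}

Together these give our main result, which answers question (a) on every closed three-manifold, $S^3$ included.

\begin{thm}\label{thm3}
Every closed three-manifold carries a nonempty set $\mathcal U$ of smooth metrics, open in the $C^2$ topology, none of which is conformal to a metric of constant $Q$-curvature.

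Moreover, given $\Lambda\geq1$, one can choose $\mathcal U$ so that no metric conformal to a member of $\mathcal U$ has $Q\geq0$, and none has $-\Lambda\leq Q\leq-1$.
\end{thm}

Question (b) fails arbitrarily close to hyperbolic metrics.

\begin{thm}\label{thm4}
Let $(M,g)$ be a closed hyperbolic three-manifold on which the first positive eigenvalue of $-\Delta_g$ satisfies $\lambda_1\leq9/8$. Then every $C^1$ neighborhood of $g$ contains a smooth metric $\hat g$ such that the $Q$-curvature of each metric in $[\hat g]$ takes both positive and negative values.
\end{thm}

Cheng's estimate \cite{Cheng} gives $\lambda_1\leq1+4\pi^2/\mathrm{diam}(M)^2$, so the hypothesis holds whenever $\mathrm{diam}(M)\geq18$. In the weaker $C^1$ topology, however, solvability is the rule.

\begin{thm}\label{thm5}
On every closed three-manifold, the smooth metrics with positive Paneitz operator form an open and dense set in the $C^1$ topology. Each of them is conformal to a metric of constant $Q$-curvature, which is unique up to scaling.
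\end{thm}

Our counterexamples are built on hyperbolic regions. We do not decide question (a) for conformal classes of positive Yamabe invariant.

The paper is arranged as follows. Section \ref{sec2} proves Theorem \ref{thm1}. Section \ref{sec3} constructs the metric of Theorem \ref{thm2} together with two test functions. Section \ref{sec4} contains the a priori estimates and the proof of Theorem \ref{thm2}, and Theorem \ref{thm3} is deduced in Section \ref{sec5}. Theorems \ref{thm4} and \ref{thm5} are proved in Sections \ref{sec6} and \ref{sec7}. We use throughout the compact embedding $H^2(M)\subset C^0(M)$ and G\aa rding's inequality
\begin{equation}\label{garding}
E_g(\varphi,\varphi)\geq2c_0\|\varphi\|_{H^2}^2-C_0\|\varphi\|_{L^2}^2,
\end{equation}
where $c_0\in(0,1]$ and $C_0>0$ depend on $g$.

\section{Oscillating metrics: proof of Theorem \ref{thm1}}\label{sec2}

We add rapidly oscillating transverse trace-free waves to $g$. Such waves are familiar from the high frequency limit in general relativity \cite{Isaacson,Burnett}, where the amplitude is comparable to the wavelength. Our amplitude is the square of the wavelength. The curvature then stays bounded, and only the term $|\Ric|^2$ in \eqref{form} sees the waves in the limit.

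\begin{lem}\label{osc}
Let $F$ be smooth near a compact set $K\subset M$, with $dF\neq0$ on $K$. Then for every $G\in W^{1,1}(M)$ supported in $K$,
\[
\Big|\int_M\cos(F/\e)\,G\,dV_g\Big|\leq C(F,K)\,\e\,\|G\|_{W^{1,1}}.
\]
\end{lem}
\begin{proof}
Write $\cos(F/\e)=\e|\nabla F|^{-2}\langle\nabla F,\nabla\sin(F/\e)\rangle$ and integrate by parts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Using a partition of unity of the form $\sum\chi_i^2=1$, we write $V=\sum_{j=1}^Nb_j^2$, where each $b_j$ is smooth with compact support $K_j$ in a coordinate chart. In the $j$-th chart let $f_j$ be a positive multiple of the first coordinate. We choose the multiples one after another so that
\[
\min_{K_j}|df_j|>\max_{K_i}|df_i|\qquad\mathrm{for~~}i<j.
\]
Then $d(f_i\pm f_j)\neq0$ on $K_i\cap K_j$ for $i\neq j$. Complete $df_j/|df_j|$ to an orthonormal coframe on the chart by $1$-forms $\alpha_j,\beta_j$, and put $S_j=\alpha_j\otimes\alpha_j-\beta_j\otimes\beta_j$. Thus
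\begin{equation}\label{TT}
\mathrm{tr}_gS_j=0,\qquad S_j(\nabla f_j,\cdot)=0,\qquad|S_j|^2=2 .
\end{equation}
Define
\[
h_\e=2\e^2\sum_j\frac{b_j}{|df_j|^2}\cos(f_j/\e)S_j,\qquad A_\e=\sum_jb_j\cos(f_j/\e)S_j .
\]
Uniformly on $M$ we have $h_\e=O(\e^2)$, $\nabla h_\e=O(\e)$ and
\[
\nabla^2h_\e=-2\sum_j\frac{b_j}{|df_j|^2}\cos(f_j/\e)\,df_j\otimes df_j\otimes S_j+O(\e).
\]
For a small symmetric tensor $k$,
\[
(\Ric_{g+k}-\Ric_g)_{ab}=\frac12\big(\nabla^c\nabla_ak_{bc}+\nabla^c\nabla_bk_{ac}-\Delta k_{ab}-\nabla_a\nabla_b\mathrm{tr}_gk\big)+O\big(|k||\nabla^2k|+|\nabla k|^2\big).
\]
Take $k=th_\e$. By \eqref{TT}, every term on the right except $-\frac12\Delta k$ is $O(\e)$. Since $A_\e$ is trace-free, we get
\[
\Ric_{g+th_\e}=\Ric_g+tA_\e+O(\e),\qquad R_{g+th_\e}=R_g+O(\e).
\]
The volume form and the coefficients of the Laplacian change by $O(\e)$. Hence \eqref{form} gives
\begin{align*}
(E_{g+th_\e}-E_{g,t^2V})(u,v)={}&\int_M\Big[-4tA_\e(\nabla u,\nabla v)+\big(2t\langle\Ric_g,A_\e\rangle+t^2(|A_\e|^2-V)\big)uv\Big]dV_g\\
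&+O(\e)\|u\|_{H^2}\|v\|_{H^2}.
\end{align*}
Moreover,
\[
|A_\e|^2-V=\sum_jb_j^2\cos\frac{2f_j}{\e}+\sum_{i<j}b_ib_j\langle S_i,S_j\rangle\Big(\cos\frac{f_i+f_j}{\e}+\cos\frac{f_i-f_j}{\e}\Big).
\]
So the last integral is a finite sum of integrals of the type in Lemma \ref{osc}, each with $\|G\|_{W^{1,1}}\leq C\|u\|_{H^2}\|v\|_{H^2}$. The theorem follows.
\end{proof}

\section{A hyperbolic cusp and two test functions}\label{sec3}

The only topological input is the following theorem of R. Myers, which relies on Thurston's hyperbolization theorem \cite{Thurston}. The orientable case is in \cite{Myers82}, and the general case in \cite{Myers93}. For $S^3$ one may take the figure-eight knot.

\begin{lem}[Myers \cite{Myers82,Myers93}]\label{knot}
Every closed connected three-manifold $M$ contains a knot $\mathcal K$ such that $M\setminus\mathcal K$ carries a complete metric $g_H$ of curvature $-1$ and finite volume.
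\end{lem}

For a hyperbolic metric, $\Ric=-2g_H$ and $R=-6$, so that
\begin{equation}\label{hyp}
Q_{g_H}=\frac{15}{8},\qquad P_{g_H}=\Delta_{g_H}^2-\frac12\Delta_{g_H}-\frac{15}{16}.
\end{equation}
The end of $M\setminus\mathcal K$ is a cusp $\Sigma\times[1,\infty)$ with $g_H=y^{-2}(g_\Sigma+dy^2)$, where $(\Sigma,g_\Sigma)$ is a closed flat surface. For $a>1$, let $\Omega_a$ be the complement of $\{y\geq a\}$ in $M\setminus\mathcal K$. It is relatively compact in $M\setminus\mathcal K$.

Fix a smooth function $\rho>0$ on $M\setminus\mathcal K$ with $\rho=\sqrt y$ on the cusp. Given $L\geq3$, let $g$ be any smooth metric on $M$ such that
\[
g=\rho^4g_H\qquad\mathrm{on~~}\overline\Omega_{L+1}.
\]
On $\{1\leq y\leq L+1\}$ the metric $g=g_\Sigma+dy^2$ is flat, so $P_g=\Delta_g^2$ there. We write
\[
\Omega=\Omega_L,\qquad T=\partial\Omega=\{y=L\}.
\]
From here to the end of Section \ref{sec4}, integrals are taken with respect to $g$.

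The first test function supplies our substitute for the Kazdan--Warner condition.

\begin{lem}\label{lemz}
If $L$ is large, there exist $z\in C^2(M)$ and constants $c_1,\kappa>0$ such that $z>0$ in $\Omega$, $z=0$ in $M\setminus\Omega$, and
\begin{equation}\label{zineq}
E_g(u,z)\leq-c_1\int_\Omega u+\kappa\int_Tu\qquad\forall~0\leq u\in H^2(M).
\end{equation}
\end{lem}
\begin{proof}
Consider
\[
Z(s)=s^{1/2}-\frac{15}{8}s+\frac54s^2-\frac38s^3=\frac{15}{8}\sqrt s\int_{\sqrt s}^1(1-\sigma^2)^2d\sigma .
\]
Then $Z>0$ on $(0,1)$, and
\begin{equation}\label{Z1}
Z(1)=Z'(1)=Z''(1)=0,\qquad Z'''(1)=-\frac{15}{8}.
\end{equation}
Let $\chi$ be a smooth function on $M\setminus\mathcal K$ which is supported in $\{y>1\}$ and equals $1$ on $\{y\geq2\}$. Set $z=0$ outside $\Omega$ and
\[
z=\rho+\chi\cdot\Big(-\frac{15}{8}L^{-1/2}y+\frac54L^{-3/2}y^2-\frac38L^{-5/2}y^3\Big)\qquad\mathrm{in~~}\Omega .
\]

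On $\overline\Omega_2$ the metric $g$ does not depend on $L$, and $z\to\rho$ in $C^4(\overline\Omega_2)$ as $L\to\infty$. By \eqref{cov} and \eqref{hyp}, $P_g\rho=-\frac{15}{16}\rho^{-7}$. So for large $L$ we have $z>0$ and $P_gz<0$ on $\overline\Omega_2$. On $\{2\leq y<L\}$,
\[
z=L^{1/2}Z(y/L)>0,\qquad P_gz=\partial_y^4z=-\frac{15}{16}y^{-7/2}.
\]
Thus $P_gz\leq-c_1<0$ in $\Omega$.

By \eqref{Z1}, $z\in C^2(M)$, while $\partial_y^3z$ jumps from $-\frac{15}{8}L^{-5/2}$ to $0$ across $T$. For smooth $u$, integration by parts therefore gives
\[
E_g(u,z)=\int_\Omega zP_gu=\int_\Omega uP_gz+\frac{15}{8}L^{-5/2}\int_Tu .
\]
The outer two expressions agree for all $u\in H^2(M)$ by density, and \eqref{zineq} follows.
\end{proof}

We now fix $L$, $g$ and $z$. Let $b\in C^\infty(M)$ vanish on $\overline\Omega$ and be positive elsewhere.

\begin{lem}\label{lemw}
If $k$ is large, then $V_0=kb^2$ has the following properties.
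\begin{itemize}
\item[(1)] There exist a smooth function $w>0$ and a constant $c_2>0$ with $P_gw+V_0w\geq c_2$ on $M$.
\item[(2)] For every $\varphi\in H^2(M)$,
\[
E_{g,V_0}(\varphi,\varphi)\geq c_0\|\varphi\|_{H^2}^2-k\Big(\int_\Omega|\varphi|\Big)^2 .
\]
\end{itemize}
\end{lem}
\begin{proof}
(1) Solve $\Delta_{g_H}w_0=2w_0$ in $\Omega_{L+1}$ with $w_0=1$ on the boundary. The maximum principle gives $w_0>0$, and \eqref{hyp} gives $P_{g_H}w_0=\frac{33}{16}w_0$. Extend $\rho w_0$ to a positive smooth function $w$ on $M$. By \eqref{cov}, $P_gw>0$ on $\overline\Omega_{L+1}$. On the compact set $M\setminus\Omega_{L+1}$ we have $b^2w>0$. Hence $P_gw+kb^2w>0$ on $M$ for all large $k$.

(2) By \eqref{garding}, it suffices to show that for all large $k$,
\[
C_0\|\varphi\|_{L^2}^2\leq c_0\|\varphi\|_{H^2}^2+k\int_Mb^2\varphi^2+k\Big(\int_\Omega|\varphi|\Big)^2 .
\]
Suppose this fails along $k\to\infty$ for functions $\varphi_k$ with $\|\varphi_k\|_{L^2}=1$. They are bounded in $H^2$, so a subsequence converges uniformly. The limit has $L^2$ norm one, but it vanishes on the dense set $\Omega\cup\{b>0\}$. This is absurd.
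\end{proof}

\section{A Liouville type theorem: proof of Theorem \ref{thm2}}\label{sec4}

Fix $k$ as in Lemma \ref{lemw}. When $f>0$, inequality \eqref{zineq} will prevent a solution from being small on $T$. We add a thin, high potential wall just outside $T$ which forces it to be small there.

Choose $\beta\in C_c^\infty((0,3))$ with $0\leq\beta\leq1$ and $\beta=1$ on $[1,2]$. For $0<\delta<1/6$ with $\delta^{3/2}\leq c_0/2$, put
\[
W_\delta=\delta^{-4}\beta\Big(\frac{y-L}{\delta}\Big)^2,\qquad V=V_0+W_\delta,\qquad\eta=\delta^{3/2},
\]
where $W_\delta$ is extended by zero to $M$. Then $V$ is a sum of two squares, and $Vz\equiv0$. We use the norm
\[
N(\varphi)=\Big(\|\varphi\|_{H^2}^2+\int_MW_\delta\varphi^2\Big)^{1/2}.
\]
In this section, constants may depend on $\Lambda$ and on the objects fixed above, but not on $\delta$, $B$, $f$ or $u$. If $\|B-E_{g,V}\|<\eta$, then Lemma \ref{lemw}\,(2) and the Cauchy--Schwarz inequality give
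\begin{equation}\label{Bbounds}
B(\varphi,\varphi)\geq\frac{c_0}{2}N(\varphi)^2-k\Big(\int_\Omega|\varphi|\Big)^2,\qquad|B(\varphi,\psi)|\leq CN(\varphi)N(\psi).
\end{equation}

\begin{lem}\label{trace}
For every $\varphi\in H^2(M)$ we have $\int_T|\varphi|\leq C\delta^{3/2}N(\varphi)$.
\end{lem}
\begin{proof}
For a smooth function $v$ on $[0,2]$, write $v(s)=v(0)+v'(0)s+r(s)$, where $|r|\leq C\|v''\|_{L^2(0,2)}$. All norms on the space of affine functions are equivalent, so
\[
v(0)^2\leq C\Big(\int_0^2(v'')^2ds+\int_1^2v^2ds\Big).
\]
For smooth $\varphi$, apply this to $v(s)=\varphi(x,L+\delta s)$ and integrate over $x\in\Sigma$. This yields
\[
\int_T\varphi^2\leq C\delta^3\int_{\{L<y<L+2\delta\}}(\partial_y^2\varphi)^2+C\delta^{-1}\int_{\{L+\delta<y<L+2\delta\}}\varphi^2\leq C\delta^3N(\varphi)^2 .
\]
The lemma follows from H\"older's inequality and density.
\end{proof}

\begin{lem}\label{apriori}
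Suppose that $\|B-E_{g,V}\|<\eta$ and that $0<u\in H^2(M)$ satisfies \eqref{weak}. Let $m=\int_\Omega u$.
\begin{itemize}
\item[(1)] If $f\leq0$, then $N(u)\leq Cm$.
\item[(2)] If $1\leq f\leq\Lambda$, then $N(u)\leq C(m+\delta^{-1})$.
\end{itemize}
\end{lem}
\begin{proof}
(1) Taking $\varphi=u$ in \eqref{weak} gives $B(u,u)\leq0$. Now use \eqref{Bbounds}.

(2) Fix $d\in C^\infty(M)$ which equals $(y-L)^2$ on the collar $\{|y-L|\leq1/2\}$ and is positive outside it. Let
\[
\psi=(\delta^2+d)^{1/4}.
\]
Outside the collar, $\psi$ is bounded in $C^2$ and bounded away from zero, uniformly in $\delta$. On the collar,
\[
\psi^2+|\nabla\psi|^2+|\nabla^2\psi|^2+\psi^{-6}\leq C\big(\delta^2+(y-L)^2\big)^{-3/2}.
\]
The support of $W_\delta$ has volume at most $C\delta$, and $\psi^2\leq C\delta$ on it. Therefore
\begin{equation}\label{psi}
N(\psi)^2+\int_M\psi^{-6}\leq C\delta^{-2}.
\end{equation}
Where $u\leq\psi$ we have $u^{-7}(u-\psi)\leq0$. Where $u>\psi$ we have $u^{-7}(u-\psi)\leq u^{-6}\leq\psi^{-6}$. So taking $\varphi=u-\psi$ in \eqref{weak} gives
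\[
B(u,u)\leq B(u,\psi)+\Lambda\int_M\psi^{-6}.
\]
By \eqref{Bbounds} and \eqref{psi},
\[
\frac{c_0}{2}N(u)^2\leq km^2+C\delta^{-1}N(u)+C\delta^{-2},
\]
which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We show that $g$, $V$ and $\eta$ have the required property once $\delta$ is small. Suppose that $u>0$ satisfies \eqref{weak}, and let $m=\int_\Omega u>0$.

\medskip
\textbf{Case 1.} $f\leq0$.

Take $\varphi=w$ in \eqref{weak}. Since $P_gw+Vw\geq P_gw+V_0w\geq c_2$, Lemma \ref{apriori}\,(1) gives
\[
0\geq B(u,w)\geq\int_Mu(P_gw+Vw)-C\eta N(u)\geq(c_2-C\delta^{3/2})\,m .
\]
This is impossible for small $\delta$.

\medskip
\textbf{Case 2.} $f>0$ and $\max f\leq\Lambda\min f$.

Replacing $u$ by $au$ with $a>0$ replaces $f$ by $a^8f$, so we may assume $1\leq f\leq\Lambda$. Take $\varphi=z$ in \eqref{weak}. As $Vz\equiv0$, Lemma \ref{lemz} gives
\[
\int_\Omega zu^{-7}\leq B(u,z)\leq E_g(u,z)+C\eta N(u)\leq-c_1m+\kappa\int_Tu+C\delta^{3/2}N(u).
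\]
By Lemmas \ref{trace} and \ref{apriori}\,(2),
\begin{equation}\label{upper}
\int_\Omega zu^{-7}+c_1m\leq C\delta^{3/2}N(u)\leq C\delta^{1/2}(1+m).
\end{equation}
At each point either $u\geq1$ or $u^{-7}\geq1$, so $zu^{-7}+\frac{c_1}{2}u\geq\min\{z,\frac{c_1}{2}\}$. Hence
\begin{equation}\label{lower}
\int_\Omega zu^{-7}+c_1m\geq\int_\Omega\min\Big\{z,\frac{c_1}{2}\Big\}+\frac{c_1}{2}m\geq c_3(1+m),
\end{equation}
with $c_3>0$ independent of $\delta$. For small $\delta$, \eqref{upper} and \eqref{lower} are incompatible.
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec5}

Apply Theorem \ref{thm2} with $4\Lambda$ in place of $\Lambda$ to obtain $g$, $V$ and $\eta$. Let $\mathcal U$ be the set of smooth metrics $\hat g$ on $M$ such that
\[
\|E_{\hat g}-E_{g,V}\|<\eta,\qquad\frac12<\frac{dV_{\hat g}}{dV_g}<2 .
\]
The coefficients in \eqref{form} involve at most two derivatives of the metric, so $\mathcal U$ is open in the $C^2$ topology. By Theorem \ref{thm1}, it contains $g+h_\e$ for small $\e$.

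Let $\hat g\in\mathcal U$, and let $\tilde g=u^{-4}\hat g$ with $u>0$ smooth. By \eqref{cov}, $u$ satisfies \eqref{weak} with
\[
B=E_{\hat g},\qquad f=-\frac12Q_{\tilde g}\,\frac{dV_{\hat g}}{dV_g}.
\]
If $Q_{\tilde g}\geq0$, then $f\leq0$. If $-\Lambda\leq Q_{\tilde g}\leq-1$, then $\frac14\leq f\leq\Lambda$. Theorem \ref{thm2} excludes both. After scaling, a metric of constant $Q$-curvature would fall into one of these two cases. \qed

\section{Compactness and change of sign: proof of Theorem \ref{thm4}}\label{sec6}

We join $g$ to a conformal class with no metric of positive $Q$-curvature, along a path which avoids all $Q$-flat classes. The compactness we need comes from the normalization argument of \cite[Section 2]{Zhang}.

\begin{lem}\label{cpt}
Let $W$ be smooth and let $g_i$ be smooth metrics with $\|E_{g_i}-E_{g,W}\|\to0$. Let $u_i\geq0$ be smooth, with $P_{g_i}u_i\leq0$ and $\|u_i\|_{L^2(g)}=1$. Then a subsequence converges uniformly to some $u\geq0$, $u\not\equiv0$, and along it
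\[
\int_Mu\,(P_g\varphi+W\varphi)\,dV_g=\lim_{i\to\infty}\int_M\varphi\,P_{g_i}u_i\,dV_{g_i}\qquad\forall~\varphi\in C^\infty(M).
\]
\end{lem}
\begin{proof}
We have $E_{g_i}(u_i,u_i)\leq0$. By \eqref{garding} and the convergence of the forms, $u_i$ is bounded in $H^2$. A subsequence converges to some $u$ weakly in $H^2$ and uniformly. Then $\|u\|_{L^2(g)}=1$ and $E_{g_i}(u_i,\varphi)\to E_{g,W}(u,\varphi)$.
\end{proof}

\begin{lem}\label{strict}
Suppose that $\ker P_{\hat g}$ contains no nonnegative function other than $0$. If $[\hat g]$ contains a metric with $Q\geq0$, then it contains one with $Q>0$. The same holds for $Q\leq0$ and $Q<0$.
\end{lem}
\begin{proof}
Let $\mathcal C$ be the image of the set of positive smooth functions under the $L^2(\hat g)$ projection onto the finite dimensional space $\ker P_{\hat g}$. It is convex. If $0\notin\mathcal C$, separation gives $0\neq\zeta\in\ker P_{\hat g}$ with $\int_M\zeta\psi\,dV_{\hat g}\geq0$ for all smooth $\psi>0$. Then $\zeta\geq0$, contrary to the hypothesis.

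So some positive smooth function is orthogonal to the kernel. By the Fredholm alternative there is a smooth $\varphi$ with $P_{\hat g}\varphi>0$. If $u>0$ and $\pm P_{\hat g}u\geq0$, then $u\pm s\varphi>0$ and $\pm P_{\hat g}(u\pm s\varphi)>0$ for small $s>0$. The lemma now follows from \eqref{cov}.
\end{proof}

Let $(M,g)$ be as in Theorem \ref{thm4}.

\begin{step}
There exist smooth functions $v$ and $w>0$, and a square $V$ of a smooth function, such that on $M$
\begin{equation}\label{vw}
P_gv+t^2Vv<0\quad\forall~t\in[0,1],\qquad P_gw+Vw>0 .
\end{equation}
\end{step}

Let $-\Delta_g\phi=\lambda_1\phi$, normalized so that $|\phi|\leq1$ and $\phi(q)=-1$ at some point $q$. By \eqref{hyp},
\[
P_g\phi=\mu\phi,\qquad\mu=\lambda_1^2+\frac12\lambda_1-\frac{15}{16}\in\Big(-\frac{15}{16},\frac{57}{64}\Big].
\]
Thus $|\mu|<15/16$. Choose $a>1$ with $a|\mu|<15/16$ and put $v=1+a\phi$. Then $P_gv=-\frac{15}{16}+a\mu\phi<0$ on $M$, and $v<0$ on a small geodesic ball $B_{2r}(q)$.

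Take $b\in C_c^\infty(B_{2r}(q))$ positive on $\overline B_r(q)$, and put $V=kb^2$ with $k>0$. Since $Vv\leq0$, the first inequality in \eqref{vw} holds. Next, solve $\Delta_gw=2w$ in $M\setminus\overline B_r(q)$ with $w=1$ on $\partial B_r(q)$, and extend $w$ to a positive smooth function on $M$. Then $P_gw=\frac{33}{16}w>0$ outside $B_r(q)$, so the second inequality holds for large $k$.

\medskip
Let $h_\e$ be given by Theorem \ref{thm1} for this $V$, and put $g_{\e,t}=g+th_\e$.

\begin{step}
For all small $\e$, the following hold.
\begin{itemize}
\item[(1)] For every $t\in[0,1]$, $\ker P_{g_{\e,t}}$ contains no nonnegative function other than $0$.
\item[(2)] $[g_{\e,1}]$ contains no metric with $Q\geq0$.
\end{itemize}
\end{step}

Suppose that (1) fails along $\e_i\to0$ and $t_i\to t$. Lemma \ref{cpt} with $W=t^2V$ gives $u\geq0$, $u\not\equiv0$, with $\int_Mu(P_gv+t^2Vv)\,dV_g=0$. If (2) fails along $\e_i\to0$, the same lemma with $W=V$ gives such a $u$ with $\int_Mu(P_gw+Vw)\,dV_g\leq0$. Both conclusions contradict \eqref{vw}.

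\begin{step}
For each small $\e$ there is $t_*\in(0,1]$ such that the $Q$-curvature of every metric in $[g_{\e,t_*}]$ changes sign.
\end{step}

Let $I_\pm$ be the set of $t\in[0,1]$ for which $[g_{\e,t}]$ contains a metric with $\pm Q>0$. Both sets are relatively open, since for a fixed conformal factor the $Q$-curvature depends continuously on $t$. They are disjoint: if $u_+,u_->0$ and $Pu_+<0<Pu_-$, then $\int u_-Pu_+<0<\int u_+Pu_-$, which contradicts self-adjointness.

We have $0\in I_+$ by \eqref{hyp}, and $1\notin I_+$ by Step 2\,(2). Let $t_*=\min([0,1]\setminus I_+)$. Then $t_*\notin I_+$. Also $t_*\notin I_-$, because $t_*$ lies in the closure of $I_+$. By Step 2\,(1) and Lemma \ref{strict}, $[g_{\e,t_*}]$ contains no metric with $Q\geq0$ and none with $Q\leq0$.

Since $\|g_{\e,t_*}-g\|_{C^1}\leq C\e$, Theorem \ref{thm4} follows. \qed

\section{Positivity: proof of Theorem \ref{thm5}}\label{sec7}

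By \eqref{garding}, $P_g$ is positive if and only if $E_g(u,u)\geq c\|u\|_{H^2}^2$ for some $c>0$. By \eqref{cov}, this property depends only on $[g]$.

Let $\hat g$ be a second smooth metric and let $\Gamma$ be the difference of the Levi-Civita connections of $\hat g$ and $g$. With $\nabla$ the connection of $g$,
\[
(\Ric_{\hat g}-\Ric_g)_{jk}=\nabla_l\Gamma^l_{jk}-\nabla_j\Gamma^l_{lk}+\Gamma^l_{lm}\Gamma^m_{jk}-\Gamma^l_{jm}\Gamma^m_{lk}.
\]
Integrating by parts, we get for every tensor $X$ of class $W^{1,1}$
\begin{equation}\label{ricweak}
\Big|\int_M(\Ric_{\hat g}-\Ric_g)_{jk}X^{jk}\,dV_g\Big|\leq C\int_M\big(|\Gamma||\nabla X|+|\Gamma|^2|X|\big)dV_g .
\end{equation}

\begin{lem}\label{gauge}
If smooth metrics $g_i$ converge to $g$ in $C^1$, then for large $i$ there are smooth metrics $\hat g_i\in[g_i]$ such that $\hat g_i\to g$ in $W^{1,6}$ and $R_{\hat g_i}\to R_g$ uniformly.
\end{lem}
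\begin{proof}
Regard
\[
\mathcal L_i=-8\Delta_{g_i}+R_{g_i}-R_g+1
\]
as an operator from $W^{1,6}$ to $(W^{1,6/5})^*$, using the pairing given by $dV_g$. One integration by parts shows that $\Delta_{g_i}\to\Delta_g$ in operator norm. By \eqref{ricweak} with $X^{jk}=g_i^{jk}\varphi\zeta$,
\[
\Big|\int_M(R_{g_i}-R_g)\varphi\zeta\,dV_g\Big|\leq o(1)\|\varphi\|_{W^{1,6}}\|\zeta\|_{W^{1,6/5}}.
\]
So $\mathcal L_i$ converges in norm to $-8\Delta_g+1$, which is an isomorphism by $L^p$ elliptic theory. Hence $\varphi_i=\mathcal L_i^{-1}1$ exists for large $i$ and tends to $1$ in $W^{1,6}\subset C^0$. It is smooth by elliptic regularity. The metric $\hat g_i=\varphi_i^4g_i$ has
\[
R_{\hat g_i}=\varphi_i^{-5}\big(-8\Delta_{g_i}\varphi_i+R_{g_i}\varphi_i\big)=\varphi_i^{-5}\big(1+(R_g-1)\varphi_i\big),
\]
which converges uniformly to $R_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm5}]
\emph{Density.} Given $g$, let $V$ be a constant so large that $E_{g,V}$ is coercive. By Theorem \ref{thm1}, $P_{g+h_\e}$ is positive for small $\e$, and $g+h_\e\to g$ in $C^1$.

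\emph{Openness.} Suppose that $P_g$ is positive and $g_i\to g$ in $C^1$. Take $\hat g_i$ from Lemma \ref{gauge}. The corresponding tensors $\Gamma_i$ tend to $0$ in $L^6$. Since $H^2\subset W^{1,6}$,
\[
\|\Delta_{\hat g_i}u-\Delta_gu\|_{L^2}\leq o(1)\|u\|_{H^2}.
\]
Let $D_i=\Ric_{\hat g_i}-\Ric_g$. We insert the inequality
\[
|\Ric_{\hat g_i}|_{\hat g_i}^2\geq|\Ric_g|_{\hat g_i}^2+2\langle D_i,\Ric_g\rangle_{\hat g_i}
\]
into \eqref{form} and obtain
\[
E_{\hat g_i}(u,u)\geq E_g(u,u)-o(1)\|u\|_{H^2}^2+\int_M(D_i)_{jk}X_i^{jk}\,dV_g,
\]
where
\[
X_i^{jk}=\hat g_i^{ja}\hat g_i^{kb}\big(2u^2(\Ric_g)_{ab}-4\partial_au\,\partial_bu\big)\frac{dV_{\hat g_i}}{dV_g}.
\]
H\"older's inequality gives $\|X_i\|_{L^3}+\|\nabla X_i\|_{L^{3/2}}\leq C\|u\|_{H^2}^2$. By \eqref{ricweak}, the last integral is bounded in absolute value by
\[
C\big(\|\Gamma_i\|_{L^3}+\|\Gamma_i\|_{L^3}^2\big)\|u\|_{H^2}^2=o(1)\|u\|_{H^2}^2 .
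\]
Thus $P_{\hat g_i}$, and with it $P_{g_i}$, is positive for large $i$.

\emph{Existence and uniqueness.} If $P_g$ is positive, then $P_gu=u^{-7}$ has a positive smooth solution by the theorem of Xu and Yang \cite{XY}. Testing \eqref{main} against $u$ shows that $c>0$ for every solution, so we may scale to $c=1$. Two such solutions satisfy
\[
E_g(u_1-u_2,u_1-u_2)=\int_M(u_1^{-7}-u_2^{-7})(u_1-u_2)\,dV_g\leq0,
\]
and therefore coincide.
\end{proof}

\end{document}
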